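# The Growth Factor of Partial Pivoting on Gaussian Matrices: The Exact Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Gaussian elimination with partial pivoting on an $n\times n$ matrix with independent standard normal entries. We prove that the largest number produced during the elimination is of order $\sqrt n$, and that the growth factor is of order $\sqrt{n/\log n}$. The upper and lower bounds match up to constants, both in probability and for every moment. This determines the order of the average growth, a question that goes back to Trefethen and Schreiber. It also implies Trefethen's conjecture that growth beyond $n^{1/2+\epsilon}$ is rarer than any power of $1/n$. The proof starts from an exact product representation of the elimination. It then shows that pivoting almost preserves the rotational invariance of the rows in the directions that enter this product.

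## 1. Introduction

Gaussian elimination with partial pivoting is the default method for solving dense linear systems. At each step it selects the remaining row whose leading entry is largest in magnitude, and uses that row to clear the leading entries of the others. The outcome is a factorization $PA=LU$.

The accuracy of the method depends on the size of the intermediate numbers. Let $A^{(k)}$ be the $(n-k)\times(n-k)$ matrix that remains after $k$ steps in exact arithmetic, and put
$$
\Gamma_n=\max_{0\le k<n}\ \max_{i,j}|A^{(k)}_{ij}|,\qquad \rho_n=\frac{\Gamma_n}{\max_{i,j}|A_{ij}|}. \tag{1.1}
$$
Wilkinson's backward error analysis [12] is governed by the *growth factor* $\rho_n$. Each step at most doubles the largest entry, so $\rho_n\le 2^{n-1}$, and this bound is attained. Growth of this kind is almost never met in practice.

### 1.1 Average-case theory

The standard model for explaining this gap takes the entries of $A$ to be independent $\mathcal N(0,1)$ variables. The main earlier findings are as follows.

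1. Trefethen and Schreiber [11] found experimentally that $\mathbb E\,\Gamma_n$ is close to $n^{2/3}$ for $n\le1024$. They proposed a heuristic model based on extreme values of normal samples.
2. Trefethen and Bau [10, Lecture 22] conjectured that for all $\epsilon,q>0$ and all large $n$,
$$
\mathbb P(\rho_n>n^{1/2+\epsilon})\le n^{-q}. \tag{1.2}
$$
Trefethen later offered a prize for a proof [9].
3. Sankar [7] proved that $\rho_n\le n^{O(\log n)}$ with high probability. Huang and Tikhomirov [4] improved this to $\rho_n\le n^{C}$ for a large constant $C$.

We also recall a recent announcement by J. Urschel of a proof of (1.2), which we have not been able to consult or confirm. We therefore claim no priority for (1.2) itself, and our Appendix C may overlap with that work. A bound of the form $n^{1/2+o(1)}$ leaves the order of growth open. It does not decide whether $\mathbb E\,\Gamma_n=O(\sqrt n)$, or whether $\rho_n/\sqrt n$ tends to zero, to infinity, or to neither.

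### 1.2 This paper

We determine the order. Theorem 3.1 shows that for every fixed $q>0$,
$$
\mathbb E\,\Gamma_n^{\,q}\asymp n^{q/2},\qquad \mathbb E\,\rho_n^{\,q}\asymp\Big(\frac n{\log n}\Big)^{q/2}. \tag{1.3}
$$

The first consequence concerns **typical growth**. The average studied in [11] is of order $\sqrt n$, so the exponent $2/3$ seen there does not persist. Also $\rho_n/\sqrt n\to0$ in probability.

The second concerns **rare growth**. By Markov's inequality,
$$
\mathbb P\Big(\rho_n>\lambda\sqrt{n/\log n}\Big)\le C_q\lambda^{-q}\qquad\text{for all } n\ge2,\ \lambda>0.
$$
Taking $\lambda=n^{\epsilon}$ and $q$ large gives (1.2).

Here is a heuristic for (1.3). Suppose $k$ steps have been taken and $m$ rows remain. The entries in one column of $A^{(k)}$ are inner products of these rows with a vector $y$. Without pivoting, $|y|^2$ is a product of factors $1+\chi^2_1/\chi^2_d$ over $d=1,\dots,k$. Pivoting replaces one of the $d$ squares in each denominator by a maximum over the candidate rows, which is about $2\log m$. For $k\gg\log m$ this suggests
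$$
|y|^2\approx\exp\Big(\sum_{d\le k}\frac1{d+2\log m}\Big)\approx\frac k{2\log m}.
$$
Maximizing over the $m^2$ entries costs a factor of order $\sqrt{\log m}$, and the logarithms cancel.

### 1.3 Technical contributions

Our use of equivariance and rotational invariance echoes the work of Zhao, Sur and Candès [13] on logistic regression with Gaussian covariates. They use the equivariance of the fit under a triangular change of variables, followed by rotational invariance. This yields a representation, valid at every sample size, in which only scalar quantities remain to be estimated.

An entry of $A^{(k)}$ also comes from a regression. It is the residual in one row when a later column is fitted to the first $k$ columns on the pivot rows. Triangular equivariance lets us alter that column by earlier ones (Proposition 2.1). In orthonormal frames adapted to the pivot rows, the squared length of the coefficient vector is an exact product of scalar ratios (Lemma 2.2).

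The difficulty absent from [13] is that pivoting destroys rotational invariance. As Huang and Tikhomirov [4] observed, the remaining rows are Gaussian vectors conditioned on a random polytope, whose Gaussian measure can be very small. Our main step shows that this conditioning is nearly invisible in the planes we need. The argument is an induction with two halves. If the faces of the polytope are far from the origin and mostly nearly orthogonal, the next pivot row is almost Gaussian across the pivot direction. Such rows in turn produce faces with the same two properties.

The product formulas are Gram–Schmidt identities, as in Bartlett's decomposition [1]. For the last steps we use rectangular blocks of pivot rows, which also appear in [4, 7], and a leave-one-out argument of the kind used in high-dimensional regression [3]. Elimination without pivoting is analyzed in [8].

## 2. A stochastic representation of the elimination

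From now on $A$ has independent $\mathcal N(0,1)$ entries. Almost surely all its minors are nonzero and no ties occur. Let $x_1,\dots,x_n\in\mathbb R^n$ be the original rows of $A$, listed in the order in which they become pivot rows. We index the rows of $A^{(k)}$ by $i>k$ in the same way. The $\sigma$-field $\mathcal F_k$ is generated by $x_1,\dots,x_k$ and their positions in $A$.

We identify $\mathbb R^p$ with $\operatorname{span}(e_1,\dots,e_p)\subset\mathbb R^n$. We write $P_E$ for the orthogonal projection onto $E$, $\gamma$ for the standard Gaussian measure, and $\varphi$ for the $\mathcal N(0,1)$ density.

### 2.1 From row operations to null vectors

For $0\le k\le p\le n$, let
$$
Y(k,p)=\mathbb R^p\cap\{x_1,\dots,x_k\}^\perp ,
$$
a space of dimension $p-k$. For $j>p$, let $y(k,p,j)$ be the shortest vector in $e_j+\mathbb R^p$ that is orthogonal to $x_1,\dots,x_k$. Put $y_{k,j}=y(k,k,j)$. All these objects are $\mathcal F_k$-measurable.

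**Proposition 2.1.** *For $i,j>k$ we have $A^{(k)}_{ij}=\langle x_i,y_{k,j}\rangle$. For $k\le p<j$,*
$$
\max_{i>p}|A^{(p)}_{ij}|\le 2^{p-k}\max_{i>k}|\langle x_i,y(k,p,j)\rangle|. \tag{2.1}
$$

*Proof.* Let $x_i^{(l)}$ be row $i>l$ after $l$ steps. Its first $l$ coordinates vanish, and it differs from $x_i$ by a combination of $x_1,\dots,x_l$. With $y=y(k,p,j)$, this gives
$$
\langle x_i^{(k)},y\rangle=\langle x_i,y\rangle,\qquad \langle x_i^{(p)},y\rangle=A^{(p)}_{ij}.
$$
The case $p=k$ is the first claim. Since $x_i^{(l)}=x_i^{(l-1)}-\mu\, x_l^{(l-1)}$ with $|\mu|\le1$, each step at most doubles $\max_{i>l}|\langle x_i^{(l)},y\rangle|$. ∎

Let $\theta_k=y_{k-1,k}/|y_{k-1,k}|$. This vector spans $Y(k-1,k)$ and is $\mathcal F_{k-1}$-measurable. By Proposition 2.1, step $k$ selects the row that maximizes $|\langle x,\theta_k\rangle|$ among
$$
m_k=n-k+1
$$
candidates. Define
$$
t_k=|\langle x_k,\theta_k\rangle|,\qquad K_k=\{x:|\langle x,\theta_j\rangle|\le t_j\text{ for all }j\le k\},\qquad \nu_k=\gamma(\,\cdot\mid K_k).
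$$

### 2.2 The representation

The first lemma is the observation from [4] mentioned above.

**Lemma 2.1.** *Given $\mathcal F_k$, the remaining $n-k$ rows, in their original order, are independent with law $\nu_k$.*

*Proof.* Fix an ordered list of $k$ positions, and build $\theta_j,t_j,K_j$ from the rows in those positions. They are the first $k$ pivot rows exactly when the $j$th of them lies in $K_{j-1}$ for each $j$, and every other row lies in $K_k$. Given the listed rows, this restricts each other row separately to $K_k$. ∎

For $i\le p$, put
$$
D(i,p)=|P_{Y(i-1,p)}x_i|^2 .
$$
Since $\theta_i\in Y(i-1,p)$, we have $D(i,p)\ge t_i^2$. Let $X_{k,p}$ be the $k\times p$ matrix formed by the first $p$ coordinates of $x_1,\dots,x_k$, and let $\Delta(k,p)=\det(X_{k,p}X_{k,p}^\top)$.

**Lemma 2.2.**

*(a) For $j>k$, there are $\mathcal F_{i-1}$-measurable unit vectors $f_i\perp\theta_i$ such that*
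$$
|y_{k,j}|^2=\prod_{i=1}^k\Big(1+\frac{\langle x_i,f_i\rangle^2}{D(i,k)}\Big). \tag{2.2}
$$

*(b) For $j<k$, there are $\mathcal F_{i-1}$-measurable unit vectors $w_i\in Y(i-1,k)$, with $w_j=\theta_j$, such that*
$$
\langle\theta_j,\theta_k\rangle^2=\prod_{i=j}^{k-1}\Big(1-\frac{\langle x_i,w_i\rangle^2}{D(i,k)}\Big). \tag{2.3}
$$

*(c) For $k\le p<j$ and $v=(x_{1j},\dots,x_{kj})^\top$,*
$$
|y(k,p,j)|^2=1+v^\top(X_{k,p}X_{k,p}^\top)^{-1}v .
$$
*Moreover, $\Delta(k,p)=\prod_{i\le k}D(i,p)$ and $\Delta(k,p+1)=\Delta(k,p)\,|y(k,p,p+1)|^2$.*

*Proof.* Write $z_i=P_{Y(i-1,k)}x_i$.

(a) Let $y=y(i-1,k,j)$. By minimality, $y$ is orthogonal to $Y(i-1,k)$, and hence to $\theta_i$. The shortest vector in $y+Y(i-1,k)$ that is orthogonal to $x_i$ is
$$
y(i,k,j)=y-\langle x_i,y\rangle z_i/|z_i|^2 .
$$
Its squared length is $|y|^2+\langle x_i,y\rangle^2/D(i,k)$. Take $f_i=y/|y|$ and start from $y(0,k,j)=e_j$.

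(b) The space $Y(i,k)$ is the orthogonal complement of $z_i$ in $Y(i-1,k)$. Let $w_i$ be the direction of $P_{Y(i-1,k)}\theta_j$, or $\theta_i$ if this projection vanishes. Passing to $Y(i,k)$ multiplies the squared length of the projection by the $i$th factor in (2.3). Finally, $\theta_j\in Y(j-1,k)$ and $Y(k-1,k)=\operatorname{span}(\theta_k)$.

(c) The three identities are the minimum-norm solution of $X_{k,p}z=-v$, Gram–Schmidt on the rows of $X_{k,p}$, and the determinant formula for a rank-one update. ∎

If rows were taken in a fixed order, rotational invariance would make the numerators and denominators in (2.2) independent chi-square variables. We now show how much of this survives pivoting.

## 3. The growth factor in high dimensions

Fix an integer $M\ge30$, which controls the probability of exceptional events, and set
$$
\delta=\frac1{80M},\qquad \kappa=\frac{\delta^2}8,\qquad \beta=\frac\kappa{1024},\qquad \varepsilon=\frac\beta{24}.
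$$
The positive constants $c,C,C_1,C_2$ and the threshold $m_*$ depend only on $M$. We take $m_*$ large enough for each of finitely many inequalities below. Put
$$
a_k=\sqrt{2\log m_k},\qquad \eta_k=m_k^{-\varepsilon^2/2}.
$$

### 3.1 The distribution of a pivot row

Let $\mathcal T_k$ be the event that $t_k\ge(1-\varepsilon)a_k$. On this event $t_k^2\ge\log m_k$. Let $\mathcal O_k$ be the event that, for every $j<k$,
$$
|\langle\theta_j,\theta_k\rangle|\le1-\delta,\qquad\text{and}\qquad |\langle\theta_j,\theta_k\rangle|\le m_j^{-\beta}\ \text{ if }\ k-j>m_j^\kappa. \tag{3.1}
$$
The events
$$
\mathcal G_k=\mathcal O_1\cap\dots\cap\mathcal O_k\cap\mathcal T_1\cap\dots\cap\mathcal T_{k-1}\in\mathcal F_{k-1}
$$
decrease in $k$, and $\mathcal G_1$ always holds.

**Proposition 3.1.** *Suppose that $m_k\ge m_*$. On $\mathcal G_k$, the following hold conditionally on $\mathcal F_{k-1}$.*

*(a) The event $\mathcal T_k$ fails with probability at most $\exp(-m_k^\varepsilon)$.*

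*(b) For every unit vector $f\perp\theta_k$, the density of $\langle x_k,f\rangle$ is at most $(1+\eta_k)\varphi$.*

*(c) For every unit vector $w$, we have $|\langle x_k,w\rangle|\ge1/4$ with probability at least $0.55$.*

*(d) The covariance of $\nu_{k-1}$ is at least $(1-\eta_k)I$. For every subspace $E$ of dimension $d$ and every $r\in(0,1]$,*
$$
\nu_{k-1}\big(|P_Ex|\le r\varepsilon a_k\big)\le2m_kr^d .
$$

The proof is in Appendix A. Parts (a) and (c), together with (2.3), keep the events $\mathcal G_k$ in force until few rows remain. For an integer $m\ge m_*$, write
$$
k_0=\max(n-m,0),\qquad \Lambda=\max_{j>k_0}|y_{k_0,j}|^2 .
$$

**Proposition 3.2.** *We have $\mathbb P(\mathcal G_{k_0+1})\ge1-Cm^{2-M}$.*

### 3.2 The entries of the reduced matrices

The next result is the rigorous form of the upper bound in the heuristic of Section 1.2. It is proved, along with Proposition 3.2, in Appendix B.

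**Proposition 3.3.** *Let $m_*\le m\le n$. On $\mathcal G_{k_0+1}$, outside an event of probability $Cm^{3-M}$,*
$$
\max_{k\le k_0}\max_{i,j}|A^{(k)}_{ij}|\le C\sqrt n\qquad\text{and}\qquad\Lambda\le Cn .
$$

In the last $m$ steps there are too few candidates for this argument to succeed with probability so close to one. The doubling bound would cost a factor $2^m$, which is too large to give moments. Appendix C replaces it by a power of $m$ whose exponent does not depend on $M$.

**Proposition 3.4.** *Let $m\ge m_*$. On $\mathcal G_{k_0+1}$, outside an event of probability $Cm^{3-M}$,*
$$
\max_{k\ge k_0}\max_{i,j}|A^{(k)}_{ij}|\le m^{11}\sqrt\Lambda .
$$

### 3.3 The order of growth

**Theorem 3.1.** *For every $q>0$ there are constants $0<c_q<C_q<\infty$ such that, for all $n\ge2$,*
$$
c_q\,n^{q/2}\le\mathbb E\,\Gamma_n^{\,q}\le C_q\,n^{q/2},\qquad
c_q\Big(\frac n{\log n}\Big)^{q/2}\le\mathbb E\,\rho_n^{\,q}\le C_q\Big(\frac n{\log n}\Big)^{q/2}.
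$$
*Furthermore, with probability tending to one, $\max_k|U_{kk}|\ge\frac12\sqrt n$ and $\rho_n\ge\frac16\sqrt{n/\log n}$.*

*Proof.* For every integer $m\ge m_*$,
$$
\mathbb P\big(\Gamma_n>Cm^{11}\sqrt n\big)\le Cm^{3-M}.
$$
For $m\le n$ this follows from Propositions 3.2–3.4. For $m>n$ we have $k_0=0$ and $\Lambda=1$, so Proposition 3.4 alone suffices. Choosing $M>11q+3$ gives the upper bound on $\mathbb E\,\Gamma_n^q$.

For large $n$, independence of the entries gives $\mathbb P(\max|A_{ij}|<\sqrt{\log n})\le\exp(-n^{4/3})$. Since $\rho_n\le2^{n-1}$,
$$
\mathbb E\,\rho_n^{\,q}\le(\log n)^{-q/2}\,\mathbb E\,\Gamma_n^{\,q}+2^{qn}\exp(-n^{4/3}).
$$

For the lower bounds, $\prod_kU_{kk}^2=(\det A)^2$ is distributed as a product of independent variables $\chi_1^2,\dots,\chi_n^2$. Because $\mathbb E|\log(\chi_k^2/k)|\to0$, the ratio $|\det A|^{2/n}/(n!)^{1/n}$ tends to one in probability. Also $(n!)^{1/n}\ge n/e$ and $e<4$. Hence $\Gamma_n\ge\max_k|U_{kk}|\ge\sqrt n/2$ with probability tending to one.

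A union bound gives $\max|A_{ij}|\le3\sqrt{\log n}$ with probability tending to one. This proves the remaining claims for large $n$. The constants absorb the finitely many other values. ∎

The growth factor is sometimes defined with $\max|U_{ij}|$ in place of $\Gamma_n$, as in [10]. This quantity lies between $\max_k|U_{kk}|$ and $\Gamma_n$, so the theorem holds for it as well.

## 4. Discussion

Partial pivoting keeps the entries of a Gaussian matrix at the scale $\sqrt n$, which is the least that the determinant allows. No other pivoting rule, including complete pivoting, can improve on it by more than a constant factor in this model. Our results concern exact arithmetic, and the constants from the proof are far too large for numerical use.

Three questions remain: (a) whether $\Gamma_n/\sqrt n$ converges in distribution, (b) how fast its tail decays, beyond being faster than every power, and (c) whether (1.3) holds for other distributions of the entries, for which rotational invariance is not available.

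## Appendix A. Proof of Proposition 3.1

### A.1 Gaussian vectors conditioned on slabs

Let $K$ be a symmetric convex set with nonempty interior, let $\nu=\gamma(\cdot\mid K)$, and let $E$ be a subspace of dimension $d$. Under $\nu$, the density of $P_Ex$ with respect to the standard Gaussian measure on $E$ is
$$
g_E(u)=\gamma_{E^\perp}\{z:z+u\in K\}/\gamma(K).
$$
This function is even. It is log-concave by Prékopa's theorem that marginals of log-concave functions are log-concave [6]. It is therefore nonincreasing along rays from the origin. Since it integrates to one, $g_E(0)\ge1$.

**Lemma A.1.** *Let $s>0$.*

*(a) Under $\nu$, $|P_Ex|^2$ is stochastically smaller than $\chi^2_d$. In particular, $\nu(|P_Ex|^2>2d+3s)\le e^{-s}$.*

*(b) If the covariance of $\nu$ is at least $(1-\eta)I$, then*
$$
\nu\big(|P_Ex|<\sqrt{(1-\eta)d}-1-s\big)\le e^{-s^2/2}.
$$

*(c) Suppose $K=\bigcap_j\{|\langle x,\theta_j\rangle|\le t_j\}$ for unit vectors $\theta_j$. Let $u\in E$ satisfy $b_j:=|\langle\theta_j,u\rangle|\le t_j-1$ for all $j$. Then*
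$$
\frac{g_E(u)}{g_E(0)}\ge1-2\sum_jb_j\,e^{-(t_j-b_j)^2/2}. \tag{A.1}
$$

*Proof.* (a) Given its direction, the length of $P_Ex$ has the $\chi_d$ density multiplied by a nonincreasing function. The tail bound follows from $\mathbb P(\chi_d^2>d+2\sqrt{ds}+2s)\le e^{-s}$ [5].

(b) By Caffarelli's contraction theorem [2], $\nu$ is the image of $\gamma$ under a 1-Lipschitz map. Hence $|P_Ex|$ has variance at most one, and it falls $s$ below its mean with probability at most $e^{-s^2/2}$. The variance bound shows that the mean is at least $\sqrt{(1-\eta)d}-1$.

(c) Let $z$ be a standard Gaussian vector in $E^\perp$, conditioned to lie in $K$. Then
$$
\frac{g_E(u)}{g_E(0)}\ge\mathbb P(z+u\in K)\ge1-\sum_j\mathbb P\big(t_j-b_j<|\langle z,\theta_j\rangle|\le t_j\big).
$$
Put $\sigma=|P_{E^\perp}\theta_j|\le1$. If $\sigma=0$, the $j$th term vanishes. Otherwise $\langle z,\theta_j\rangle/\sigma$ has density $\psi\varphi$, with $\psi$ even and nonincreasing on $[0,\infty)$. Thus $\psi(s)\le1/\gamma([-1,1])\le3/2$ for $s\ge1$.

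Since $s\varphi(s)$ decreases on $[1,\infty)$, the density of $\langle z,\theta_j\rangle$ at $s\ge1$ is at most $\frac32\varphi(s/\sigma)/\sigma\le\frac32\varphi(s)$. The $j$th term is therefore at most $3b_j\varphi(t_j-b_j)$. ∎

### A.2 The marginals are nearly Gaussian

**Lemma A.2.** *Suppose that $m_k\ge m_*$ and $\mathcal G_k$ holds, and take $K=K_{k-1}$. Let $u=\alpha\theta_k+v$ with $|\alpha|\le(1+\varepsilon)a_k$ and $|v|\le\varepsilon a_k$. Then, for every subspace $E$ containing $u$,*
$$
g_E(u)\ge(1-m_k^{-\varepsilon})\,g_E(0).
$$

*Proof.* We bound the sum in (A.1). Note that $|u|\le2a_k$, and that $a_k\le a_j$ and $k-j=m_j-m_k$ for $j<k$.

*Indices with $k-j\le m_j^\kappa$.* These satisfy $m_j\le2m_k$, so there are at most $(2m_k)^\kappa$ of them. By $\mathcal T_j$ and (3.1),
$$
t_j-b_j\ge\big(1-\varepsilon-(1+\varepsilon)(1-\delta)-\varepsilon\big)a_j\ge\delta a_j/2\ge1 .
$$
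Hence $e^{-(t_j-b_j)^2/2}\le m_k^{-2\kappa}$. These indices contribute at most $Ca_km_k^{-\kappa}$.

*Indices with $k-j>m_j^\kappa$.* Here (3.1) gives $b_j\le2\varepsilon a_j$. So $t_j-b_j\ge(1-3\varepsilon)a_j\ge1$, and
$$
e^{-(t_j-b_j)^2/2}\le m_j^{-1+6\varepsilon}.
$$
For $N=m_k,2m_k,4m_k,\dots$, let $I_N=\{j<k:N\le m_j<2N\}$. By (3.1), the absolute row sums of the Gram matrix of $(\theta_j)_{j\in I_N}$ are at most
$$
1+2(2N)^\kappa+N^{1-\beta}\le4N^{1-\beta}.
$$
This bounds the norm of that matrix. By Cauchy–Schwarz,
$$
\sum_{j\in I_N}b_j\le2N^{1-\beta/2}|u|=2N^{1-12\varepsilon}|u| .
$$
Summing over $N$, these indices contribute at most $Ca_km_k^{-6\varepsilon}$.

Since $\kappa>6\varepsilon$, the total loss in (A.1) is at most $m_k^{-\varepsilon}$ for $m_k\ge m_*$. ∎

### A.3 Completion of the proof

In this subsection, write $m=m_k$, $a=a_k$, $\theta=\theta_k$, $\nu=\nu_{k-1}$ and $\zeta=m^{-\varepsilon^2}$. A standard normal variable exceeds $\varepsilon a$ in magnitude with probability at most $\zeta$, and $m^{-\varepsilon}\le\zeta$.

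Fix a unit vector $f\perp\theta$. Let $g(\alpha,s)=g_E(\alpha\theta+sf)$ for $E=\operatorname{span}(\theta,f)$. The rectangle
$$
Q=\{|\alpha|\le(1+\varepsilon)a,\ |s|\le\varepsilon a\}
$$
has Gaussian measure at least $1-2\zeta$. By Lemma A.2, $g\ge(1-\zeta)g(0,0)$ on $Q$. As $g$ integrates to one and is largest at the origin,
$$
g\le1+4\zeta\ \text{ everywhere},\qquad g\ge1-\zeta\ \text{ on }Q. \tag{A.2}
$$

(a) By (A.2),
$$
\nu\big(|\langle x,\theta\rangle|\ge(1-\varepsilon)a\big)\ge c\,a^{-1}m^{-(1-\varepsilon)^2}\ge m^{-1+\varepsilon}.
$$
By Lemma 2.1, all $m$ candidates miss this set with probability at most $\exp(-m^\varepsilon)$.

(b) Let $F$ be the distribution function of $|\langle x,\theta\rangle|$ under $\nu$. The pair $(T,N)=(\langle x_k,\theta\rangle,\langle x_k,f\rangle)$ has density
$$
mF(|\alpha|)^{m-1}g(\alpha,s)\varphi(\alpha)\varphi(s).
$$
Given $T=\alpha$ with $|\alpha|\le(1+\varepsilon)a$, the density of $N$ is proportional to $g(\alpha,\cdot)\varphi$. By (A.2) it is at most
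$$
(1+4\zeta)(1-\zeta)^{-2}\varphi\le(1+7\zeta)\varphi. \tag{A.3}
$$
The region $|\alpha|>(1+\varepsilon)a$ adds at most $2m^{1-(1+\varepsilon)^2}\varphi\le\zeta\varphi$ to the density of $N$. Finally, $8\zeta\le\eta_k$.

(c) Write $w=\mu\theta+\mu'f$ with a unit vector $f\perp\theta$. Condition on $T=\alpha$, where $2\le|\alpha|\le(1+\varepsilon)a$. If $|\mu'|\ge1/2$, the event $|\mu\alpha+\mu'N|<1/4$ confines $N$ to an interval of length at most one. If $|\mu'|<1/2$, it forces $|N|>2$. In both cases (A.3) bounds its probability by $0.4(1+7\zeta)$. The other values of $T$ have probability at most $\exp(-m^\varepsilon)+\zeta$. The sum is below $0.45$.

(d) Apply Lemma A.2 with $\alpha=0$. For a line $E$ it gives $g_E\ge1-\zeta$ on $[-\varepsilon a,\varepsilon a]$. The variance along $E$ is then at least $1-Ca\zeta\ge1-\eta_k$.

For general $E$, the same lemma shows that on the ball of radius $\varepsilon a$, the Lebesgue density of $P_Ex$ is at least $\zeta/2$ times its global maximum. The ball of radius $r\varepsilon a$ therefore has probability at most $2\zeta^{-1}r^d\le2mr^d$. ∎

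## Appendix B. Proofs of Propositions 3.2 and 3.3

Given $\mathcal F_{i-1}$, the row $x_i$ is one of $m_i$ samples from $\nu_{i-1}$. So each probability bound in Lemma A.1(a,b) applies to $x_i$ after multiplication by $m_i$.

### B.1 Proof of Proposition 3.2

We may assume $m<n$. If $\mathcal G_{k_0+1}$ fails, then one of two things happens:

- $\mathcal G_k\cap\mathcal T_k^c$ occurs for some $k\le k_0$;
- for some pair $j<k\le k_0+1$, the event $\mathcal G_{k-1}\cap\mathcal T_{k-1}$ occurs and (3.1) fails.

Proposition 3.1(a) handles the first case. We show that the second has probability at most $2m_j^{-M}$ for each pair. Put $d_*=\lceil8M\log m_j\rceil$. All factors in (2.3) lie in $[0,1]$, so any of them may be dropped.

*Case $k-j+1<2d_*$.* Here $k-j\le m_j^\kappa$, so only the first bound in (3.1) is required. By Lemma A.1(a), except with probability $m_j^{-M}$,
$$
D(j,k)\le4d_*+3(M+1)\log m_j\le40M\log m_j .
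$$
On $\mathcal T_j$, the first factor in (2.3) is then $1-t_j^2/D(j,k)\le1-1/(40M)$. Hence $|\langle\theta_j,\theta_k\rangle|\le1-\delta$.

*Case $k-j+1\ge2d_*$.* Let $d_i=k-i+1$, the dimension of $Y(i-1,k)$. Consider the steps $i\ge j$ with $d_i>d_*$. Call such a step *successful* if $\mathcal G_i$ fails or if
$$
\frac{\langle x_i,w_i\rangle^2}{D(i,k)}\ge\frac1{64d_i}.
$$
Lemma A.1(a) with $s=2\log m_i$ gives $D(i,k)\le4d_i$, except with conditional probability $1/m_i$. With Proposition 3.1(c), this shows that each step is successful with probability at least $1/2$ given $\mathcal F_{i-1}$.

Let $r=\lfloor\log_2((k-j+1)/d_*)\rfloor\ge1$. For each $d\in\{d_*,2d_*,\dots,2^{r-1}d_*\}$, consider the block of $d$ steps with $d<d_i\le2d$. By comparison with a binomial variable, the block has at least $d/4$ successes, except with probability $e^{-d/8}$. These exceptional probabilities sum to at most $2m_j^{-M}$.

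On $\mathcal G_{k-1}$, a block with $d/4$ successes contributes a factor at most $e^{-1/512}$ to (2.3). Therefore
$$
|\langle\theta_j,\theta_k\rangle|\le e^{-r/1024}\le1-\delta .
$$
If $k-j>m_j^\kappa$, then $r\ge\kappa\log m_j$, and so $e^{-r/1024}\le m_j^{-\beta}$. Thus (3.1) holds.

Each $j$ is the smaller index in at most $m_j$ pairs. The total failure probability is at most
$$
\sum_{l\ge m}\big(\exp(-l^\varepsilon)+2l^{1-M}\big)\le Cm^{2-M}.\qquad∎
$$

### B.2 Proof of Proposition 3.3

Fix $0\le k\le k_0$ and $j>k$, and put $\ell=\log m_k$. We claim that
$$
\mathbb P\big(\mathcal G_{k_0+1}\cap\{|y_{k,j}|^2>Cn/\ell\}\big)\le Cm_k^{-M}. \tag{B.1}
$$
This is clear for $k=0$, because $y_{0,j}=e_j$. For $k\ge1$ we use (2.2), again with $d_i=k-i+1$.

*The denominators.* On $\mathcal G_i$, apply Proposition 3.1(d) and Lemma A.1(b) with $s^2=2(M+2)\log m_i$. Except with conditional probability $m_i^{-M-1}$,
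$$
D(i,k)\ge(1-\eta_i)d_i-C_1\sqrt{d_i\log m_i}.
$$
On $\mathcal T_i$ we also have $D(i,k)\ge\log m_i$. Define deterministic weights $\omega_i$ by
$$
1/\omega_i=\max\Big\{\log m_i,\ (1-\eta_i)d_i-C_1\sqrt{d_i\log m_i}\Big\}.
$$
On $\mathcal G_{k_0+1}$, outside an event of probability $Cm_k^{-M}$, we obtain
$$
\log|y_{k,j}|^2\le S:=\sum_{i=1}^k\mathbf 1_{\mathcal G_i}\,\omega_i\langle x_i,f_i\rangle^2. \tag{B.2}
$$

*The weights.* We always have $\omega_i\le1/\ell$. Since $d_i\le m_i\le m_kd_i$, we also have
$$
\eta_i\le\min\big(1/4,\ d_i^{-\varepsilon^2/2}\big),\qquad \log m_i\le\ell+\log d_i .
$$
For $C_2$ large and $d_i\ge C_2\ell$, it follows that $\omega_i\le2/d_i$ and
$$
(1+\eta_i)\omega_i\le\frac1{d_i}\Big(1+Cd_i^{-\varepsilon^2/2}+C\sqrt{\frac{\ell+\log d_i}{d_i}}\Big).
$$
The two error terms have bounded sums over $d_i\ge C_2\ell$. For the at most $C_2\ell$ other indices we use $\omega_i\le1/\ell$. This gives
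$$
\sum_i(1+\eta_i)\omega_i\le\log(n/\ell)+C,\qquad\sum_i\omega_i^2\le C/\ell. \tag{B.3}
$$

*The numerators.* For $0\le s\le1/4$ we have $(1-2s)^{-1/2}\le1+s+3s^2$. Apply Proposition 3.1(b) to the nonnegative function $z\mapsto e^{sz^2}-1$. On $\mathcal G_i$,
$$
\mathbb E\big[e^{s\langle x_i,f_i\rangle^2}\mid\mathcal F_{i-1}\big]\le1+(1+\eta_i)(s+3s^2)\le\exp\big((1+\eta_i)s+6s^2\big).
$$
Take $s=\ell\omega_i/4$ and condition successively. By (B.3),
$$
\mathbb E\,e^{\ell S/4}\le\exp\Big(\frac\ell4\big(\log(n/\ell)+C\big)\Big).
$$
Markov's inequality gives
$$
\mathbb P\big(S>\log(n/\ell)+C+4M\big)\le e^{-M\ell}=m_k^{-M}.
$$
With (B.2), this proves (B.1).

*The entries.* Given $\mathcal F_k$, Lemmas 2.1 and A.1(a) show that each remaining row $x$ satisfies $|\langle x,y_{k,j}\rangle|\le\sqrt{2M\ell}\,|y_{k,j}|$, except with probability $m_k^{-M}$. When $|y_{k,j}|^2\le Cn/\ell$, this bound is $C\sqrt n$.

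The matrix $A^{(k)}$ has fewer than $m_k^2$ entries. A union bound over these entries and over $k\le k_0$ costs $C\sum_{l\ge m}l^{2-M}\le Cm^{3-M}$. The bound on $\Lambda$ is the case $k=k_0$ of (B.1). ∎

## Appendix C. Proof of Proposition 3.4

Put $h=\lceil\log m\rceil$ and $H=32Mh$. We bound $|y(k,p,j)|$ for $p-k=2h$, and then apply (2.1) over only $2h$ steps.

### C.1 Bounds on the rows

Condition on $\mathcal F_{k_0}$, assume $\mathcal G_{k_0+1}$, and let $\nu=\nu_{k_0}$. The covariance of $\nu$ is at least $0.81\,I$, and
$$
\nu\big(|P_Ex|\le r\varepsilon\sqrt{2\log m}\big)\le2m\,r^{\dim E}\qquad(0<r\le1). \tag{C.1}
$$
For $m\le n$ this is Proposition 3.1(d) at step $k_0+1$. For $m>n$ we have $\nu=\gamma$, and the same proof applies with $g_E\equiv1$.

For a fixed subspace $E$ of dimension $d$, each of the following statements fails with $\nu$-probability at most $2m^{-M}$:

- $|P_Ex|^2\ge d/4$ if $d\ge H$, by Lemma A.1(b) with $s^2=2M\log m$;
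- $|P_Ex|^2\ge ch$ if $d\ge h$, by (C.1) with $r=e^{-M-1}$;
- $|P_Ex|^2\le3H$ if $d\le H$, by Lemma A.1(a) with $s=M\log m$.

We need these bounds for $x=x_i$, $i>k_0$, with a subspace $E$ determined by $x_1,\dots,x_{i-1}$. For each of the at most $m$ remaining rows $z$, run $i-1$ steps of the elimination with $z$ deleted, and let $E^{(z)}$ be the resulting subspace. Given $\mathcal F_{k_0}$, it is independent of $z$. If $x_i=z$, deleting $z$ does not change the first $i-1$ pivots, so $E=E^{(z)}$. Each statement therefore fails for $x_i$ with probability at most $2m^{1-M}$.

The difference $D(i,p+s)-D(i,p)$ is the squared length of the projection of $x_i$ onto such a subspace, of dimension $s$. Thus, outside an event of probability $Cm^{3-M}$, for all $k_0<i\le p\le n$ and $d=p-i+1$,
$$
D(i,p)\ge d/4\ \text{ if }d\ge H,\qquad D(i,p)\ge ch\ \text{ if }d\ge h, \tag{C.2}
$$
$$
D(i,p+s)-D(i,p)\le3H\qquad\text{if }s\in\{h,H\}\text{ and }p+s\le n. \tag{C.3}
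$$
The space $Y(k_0,n)$ has dimension at most $m$. By Lemma A.1(a), we may also assume that
$$
|P_{Y(k_0,n)}x_i|\le m\qquad\text{for all }i>k_0. \tag{C.4}
$$

### C.2 Bounds on the columns

Here we do not condition on $\mathcal F_{k_0}$. For $k_0\le k\le p\le n$ and $j>p$, put
$$
\tau(k,p)=1+\operatorname{tr}(X_{k,p}X_{k,p}^\top)^{-1},\qquad Z(k,p,j)=\frac{|y(k,p,j)|^2}{\tau(k,p)},
$$
with $\tau(0,p)=1$. Note that $\tau(k,p)$ is nonincreasing in $p$.

The first $p$ columns of $A$ determine the positions of the first $k$ pivot rows and the matrix $X_{k,p}$. Given these columns, the vector $v$ in Lemma 2.2(c) is standard Gaussian. By rotational invariance, $Z(k,p,j)$ is then distributed as a convex combination of the constant $1$ and $\chi_1^2$ variables. Jensen's inequality gives the conditional bounds
$$
\mathbb E\,e^{Z/4}\le\sqrt2,\qquad\mathbb E\,Z^{-1/4}\le2 .
$$
Hence $\mathbb P(Z(k,p,j)>m)\le\sqrt2\,e^{-m/4}$. Revealing the columns one at a time also gives
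$$
\mathbb P\Big(\prod_{l=p}^{p+s-1}Z(k,l,l+1)<m^{-s}\Big)\le(2m^{-1/4})^s\le m^{-M}\qquad(s\in\{h,H\}).
$$
We discard all these events, at a total cost of $Cm^{3-M}$. The rest of the proof is deterministic.

### C.3 Comparing the two

For $s\in\{h,H\}$ and $k_0\le k\le p\le n-s$, let
$$
R_s(k,p)=\Big(\frac{\Delta(k,p+s)}{\Delta(k,p)}\Big)^{1/s}.
$$
By Lemma 2.2(c), this is the geometric mean of $|y(k,l,l+1)|^2$ over $p\le l<p+s$. The column bounds, and the inequality $|y(k_0,l,l+1)|\le|y_{k_0,l+1}|$, give
$$
\frac{\tau(k,p+s)}m\le R_s(k,p)\le m\,\tau(k,p),\qquad R_s(k_0,p)\le\Lambda. \tag{C.5}
$$
Expanding the determinants by rows instead, and using (C.3), we get for $k_0<i\le p$
$$
\frac{R_s(i,p)}{R_s(i-1,p)}=\Big(\frac{D(i,p+s)}{D(i,p)}\Big)^{1/s}\le\exp\Big(\frac{3H}{s\,D(i,p)}\Big). \tag{C.6}
$$

*The scale $H$.* Let $k_0\le k\le n-2H$ and $p=k+H$. For $k_0<i\le k$, the numbers $d=p-i+1$ are distinct and lie in $(H,m]$. By (C.2), (C.5) and (C.6),
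$$
R_H(k,p)\le\Lambda\exp\Big(\sum_{H<d\le m}\frac{12}d\Big)\le m^{12}\Lambda .
$$
Therefore
$$
\tau(k,k+2H)\le m^{13}\Lambda. \tag{C.7}
$$

*The scale $h$.* Let $k_0\le k\le n-2h$, $p=k+h$ and $k'=\max(k_0,p-2H)$. Then $R_h(k',p)\le m^{14}\Lambda$. This follows from (C.5) if $k'=k_0$, and from (C.5) and (C.7) otherwise.

There are at most $2H$ indices $i$ with $k'<i\le k$, and each has $D(i,p)\ge ch$ by (C.2). Their factors in (C.6) multiply to at most $\exp(6H^2/(ch^2))=C$. By (C.5),
$$
\tau(k,k+2h)\le Cm^{15}\Lambda. \tag{C.8}
$$

*The entries.* Let $k_0\le p<j\le n$, and put $k=\max(k_0,p-2h)$ and $y=y(k,p,j)$. If $k=k_0$, then $|y|^2\le\Lambda$. Otherwise (C.8) and $Z(k,p,j)\le m$ give $|y|^2\le Cm^{16}\Lambda$.

Since $y\in Y(k_0,n)$, (C.4) gives $|\langle x_i,y\rangle|\le m|y|$ for all $i>k$. By (2.1) and $4^h\le4m^{1.4}$,
$$
\max_{i>p}|A^{(p)}_{ij}|\le4^h\cdot Cm^9\sqrt\Lambda\le m^{11}\sqrt\Lambda
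$$
for $m\ge m_*$. ∎
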